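\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Entire functions of finite type with bounded Siegel discs}
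\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a transcendental entire function with finitely many singular values. We prove that a Siegel disc of $f$ with rotation number of bounded type is a bounded quasidisc, unless there is a set of singular values over which $f$ has unbounded degree and whose orbits accumulate simultaneously at each boundary point of the disc. When $f$ has finitely many critical points, the only possible obstruction is thus the orbit of an asymptotic value. In particular, all bounded type Siegel discs of the maps $Pe^Q$ with $P(0)=0$, and of the maps $\lambda\sin z$, are bounded quasidiscs, whatever their centre and period.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Siegel disc} of a holomorphic map $f$ is a periodic Fatou component $\Delta$ on which the first return map is conformally conjugate to an irrational rotation $z\mapsto e^{2\pi i\theta}z$ of the unit disc. Its shape is best understood when the rotation number $\theta$ is of \emph{bounded type}, which means that there is $\kappa\in(0,1)$ with
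\begin{equation}\label{eqn:boundedtype}
 \dist(n\theta,\Z)\geq \kappa/n\qquad\text{for all } n\geq 1.
\end{equation}
For a rational map, every such disc is a \emph{quasidisc}, that is, the image of a round disc under a quasiconformal map of the sphere. This is a theorem of Zhang \cite{Zha11}; the quadratic case goes back to Douady and Herman \cite{Dou87}, and the case of polynomials to unpublished work of Shishikura.

For transcendental entire functions the statement is false. If $\lambda=e^{2\pi i\theta}$ with $\theta$ of bounded type, then the Siegel disc of $z\mapsto\lambda e^{z-\lambda}$ is unbounded \cite{Her85}, and an unbounded Siegel disc is never a Jordan domain \cite{BW91}. This leads to the problem of deciding which bounded type Siegel discs of entire functions are bounded, and which are quasidiscs; see the introduction of \cite{YZZ26}. There are boundedness criteria that hold for all rotation numbers \cite{Rem08}, but they presuppose information about $\partial\Delta$, for instance that $f$ maps it homeomorphically onto itself.

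Unconditional results have been obtained by quasiconformal surgery in particular families. Zakeri \cite{Zak10}, extending \cite{Gey01,KZ09}, treated the maps $Pe^Q$, where $P$ and $Q$ are polynomials, provided that the disc is centred at the asymptotic value $0$. Zhang \cite{Zha05} treated the disc of $e^{2\pi i\theta}\sin z$ centred at $0$, and Ch\'eritat and Epstein \cite{CE18} studied maps with two finite singular values, one of which is the centre of the disc. Very recently, Yang, Zhang and Zhang \cite{YZZ26} introduced a new model to handle the invariant disc of $e^{1-\lambda}ze^z$ centred at $\lambda-1$, to which Zakeri's method does not apply.

Our purpose is to prove a criterion that needs no formula for $f$ and no assumption on the centre of the disc. Let $S(f)$ be the closure of the set of critical values and finite asymptotic values of $f$; its elements are the \emph{singular values}. We work in the \emph{Speiser class}
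\[ \Sp:=\{f\colon\C\to\C\text{ transcendental entire}\colon S(f)\text{ is finite}\}, \]
whose members are also said to be of \emph{finite type}. The following notion singles out the sets of singular values over which $f$ behaves like a polynomial.

\begin{defn}[Tame and wild sets]\label{defn:tame}
Let $f\in\Sp$. A set $A\subset S(f)$ is \emph{tame} if there is a number $N$ with the following property. Whenever $D\subset\C$ is a simply-connected domain with $D\cap S(f)\subset A$, each component of $f^{-1}(D)$ is mapped properly onto $D$, with degree at most $N$. Otherwise, $A$ is \emph{wild}.
\end{defn}

For example, $\{0\}$ is wild for the exponential map. For the sine function, $\{1\}$ and $\{-1\}$ are tame, while $\{1,-1\}$ is wild.

\begin{thm}[Bounded Siegel discs]\label{thm:main}
Let $f\in\Sp$, and let $\Delta$ be a Siegel disc of $f$, of any period, whose rotation number is of bounded type. Then at least one of the following holds:
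\begin{enumerate}[{\normalfont(1)}]
\item\label{item:good} $\Delta$ is a bounded quasidisc, and the boundary of some disc in its cycle contains a critical point of $f$;
\item\label{item:wild} there is a wild set $A\subset S(f)$ such that, for each $\zeta\in\partial\Delta$, there are integers $n_k\to\infty$ with $f^{n_k}(v)\to\zeta$ for all $v\in A$.
\end{enumerate}
\end{thm}

It is classical that $\partial\Delta$ lies in the closure of the union of all singular orbits. The content of the theorem is that the regularity of $\Delta$ can only be destroyed by the orbit of a wild set; the remaining singular orbits may behave in any way. The exponential map shows that case~\ref{item:wild} cannot be omitted.

To state some consequences, let us call a singular value \emph{inactive} if it is (pre\nobreakdash-)periodic, tends to infinity under iteration, or belongs to the Fatou set.

\subsection*{Maps with finitely many critical points}
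For these maps, every wild set contains an asymptotic value. Examples include all transcendental primitives of functions of the form $Pe^Q$.

\begin{cor}[Asymptotic values are the only obstruction]\label{cor:finite}
Suppose that $f\in\Sp$ has finitely many critical points, and let $\Delta$ be a Siegel disc of bounded type. Then $\Delta$ satisfies~\ref{item:good}, unless the orbit of some asymptotic value accumulates at every point of $\partial\Delta$. In particular, \ref{item:good} holds if all asymptotic values are inactive.
\end{cor}

This settles the problem for those maps in Zakeri's class that fix their asymptotic value, and contains the theorems of \cite{Zak10} and \cite{YZZ26} quoted above.

\begin{cor}[Arbitrary centres and periods]\label{cor:zakeri}
Let $f=Pe^Q$, where $P$ and $Q$ are non-constant polynomials and $P(0)=0$. Then every Siegel disc of $f$ of bounded type satisfies~\ref{item:good}.
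\end{cor}

\subsection*{Maps without asymptotic values}
We can also allow infinitely many critical points.

\begin{cor}[Bounded multiplicities]\label{cor:noasymptotic}
Suppose that $f\in\Sp$ has no finite asymptotic values, and that the multiplicities of its critical points are bounded. If a Siegel disc of bounded type does not satisfy~\ref{item:good}, then~\ref{item:wild} holds for a set $A$ with at least two elements. In particular, every such disc satisfies~\ref{item:good} if
\begin{enumerate}[{\normalfont(a)}]
\item\label{item:oneactive} all critical values of $f$, with at most one exception, are inactive, or
\item\label{item:odd} $f$ is odd and has exactly two critical values.
\end{enumerate}
\end{cor}

Part~\ref{item:odd} applies to $\lambda\sin z$ for all $\lambda\neq0$, and so extends \cite{Zha05} to discs of any centre and period.

\subsection*{Expansion and degree}
Our approach has a parallel in the work of Bergweiler, Fagella and Rempe-Gillen \cite{BFR15} on hyperbolic entire functions, whose Proposition~2.8 we use in Lemma~\ref{lem:tame}. They derive the boundedness of Fatou components from two facts. The first is that $f$, being a covering away from its singular values, expands a suitable hyperbolic metric. The second is that $f$ has finite degree on a preimage component of a disc, unless this component contains an asymptotic curve or infinitely many critical points.

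There is no uniform expansion near the boundary of a Siegel disc. We apply the two facts instead to a circle map, obtained by reflecting the dynamics in an invariant curve of $\Delta$. Let $e^{-m}$ be the smallest scale at which a wild set clusters near the circle. The second fact shows that smaller scales reduce hyperbolic lengths along the circle only by a bounded amount, and the first shows that larger scales reduce them by $O(\log m)$. So the geometry of the circle map can degenerate only polynomially in $m$, whereas the wild set is exponentially close to the circle. If $m$ is large, this discrepancy forces the wild set to follow the rotation for a very long time.

The idea of reflecting in invariant curves is due to Shishikura, and is also the basis of \cite{Zak10,Zha11}. The passage from length estimates to quasisymmetry is the argument of Herman and \'Swi\c{a}tek \cite{Her87,Swi98}. What is new here is that our circle maps need not form a compact family: we measure how they degenerate, and draw dynamical conclusions from the rate.

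\subsection*{What remains open}
We do not prove that the set $A$ in~\ref{item:wild} lies on $\partial\Delta$. Nor can we exclude that two distinct critical orbits accumulate together on the boundary of an unbounded disc. Thus our results do not cover every map $a\cos z+b$, although we expect the following.

\begin{conj}
Let $f$ be as in Corollary~\ref{cor:noasymptotic}. Then every Siegel disc of $f$ of bounded type is bounded.
\end{conj}

\subsection*{Structure of the article}
Section~\ref{sec:preliminaries} contains elementary facts about tame sets, hyperbolic metrics and circle homeomorphisms. In Section~\ref{sec:circle} we construct the circle maps and prove the main estimate, Proposition~\ref{prop:expansion}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:orbits}, and its corollaries in Section~\ref{sec:corollaries}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection*{Notation}
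We write $\D$ for the unit disc, $\T$ for its boundary and $\E:=\Ch\setminus\overline{\D}$. Reflection in $\T$ is denoted by $z\mapsto z^*$, and $\ee(x):=e^{2\pi ix}$. The length $|T|$ of an arc $T\subset\T$ is normalised so that $|\T|=1$. The Euclidean disc with centre $w$ and radius $\rho$ is $D(w,\rho)$. Hyperbolic metrics have curvature $-1$, and the annulus $\{1<|z|<R\}$ has modulus $(\log R)/(2\pi)$.

We shall quote two theorems about Siegel discs. For the first, see also \cite[Theorem~2.6]{BFR15}.

\begin{thm}[Boundaries of Siegel discs]\label{thm:quoted}
Let $\Delta$ be an invariant Siegel disc of a transcendental entire function $f$.
\begin{enumerate}[{\normalfont(a)}]
\item {\normalfont\cite{BW91}} If $\Delta$ is unbounded, then it is not a Jordan domain in $\Ch$.
\item {\normalfont\cite{GS03}} If $\Delta$ is bounded and of bounded type, then $\partial\Delta$ contains a critical point of $f$.
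\end{enumerate}
\end{thm}

\subsection*{Tame sets}
The empty set is tame, and so is every subset of a tame set. Recall that, for an entire function, preimage components of simply-connected domains are simply-connected. Recall also that $S(f^p)=\bigcup_{0\leq i<p}f^i(S(f))$ for $f\in\Sp$.

\begin{lem}[Criteria for tameness]\label{lem:tame}
Let $f\in\Sp$.
\begin{enumerate}[{\normalfont(a)}]
\item\label{item:tamefinite} If $A\subset S(f)$ contains no asymptotic value, and $f^{-1}(A)$ contains only finitely many critical points, then $A$ is tame.
\item\label{item:tamesingle} If $v\in S(f)$ is not an asymptotic value, and the points of $f^{-1}(v)$ have bounded multiplicity, then $\{v\}$ is tame.
\item\label{item:tameiterate} If $A'$ is wild for $f^p$, then $f^i(A)\subset A'$ for some $0\leq i<p$ and some set $A$ that is wild for $f$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D$ be as in Definition~\ref{defn:tame}, and let $\widetilde D$ be a component of $f^{-1}(D)$. By \cite[Proposition~2.8]{BFR15}, the map $f\colon\widetilde D\to D$ is proper, unless $D$ contains an asymptotic value or $\widetilde D$ contains infinitely many critical points. So~\ref{item:tamefinite} follows from the Riemann--Hurwitz formula. In~\ref{item:tamesingle}, $f\colon\widetilde D\setminus f^{-1}(v)\to D\setminus\{v\}$ is a covering. If $v\in D$, it is not universal, since $v$ is not an asymptotic value. Hence $f\colon\widetilde D\to D$ is equivalent to a power map, whose degree is bounded by assumption.

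For~\ref{item:tameiterate}, suppose that each of the sets $A_i:=\{v\in S(f)\colon f^i(v)\in A'\}$, $0\leq i<p$, is tame for $f$. If $D$ is simply-connected and $D\cap S(f^p)\subset A'$, then each component of $f^{-i}(D)$ meets $S(f)$ only in points of $A_i$. Multiplying degrees, we find that $A'$ is tame for $f^p$.
\end{proof}

\subsection*{Domains over an arc}
Let $T\subset\T$ be an open arc with $\overline T\neq\T$. A \emph{domain over $T$} is a simply-connected domain $U\subset\Ch$ with $U^*=U$ and $U\cap\T=T$. The largest one is the slit sphere $\Ch_T:=\D\cup T\cup\E$. For $z\notin\T$, let $\omega(z,T)$ be the harmonic measure of $T$ at $z$, in $\D$ or in $\E$. The round disc
\[ D_T:=T\cup\{z\notin\T\colon\omega(z,T)>1/2\} \]
is also a domain over $T$.

For each domain $U$ over $T$, we choose a conformal map $\sigma_U$ onto the strip $\Sigma:=\{|\im w|<\pi/2\}$ that takes $T$ onto $\R$, preserving orientation. The hyperbolic density of $\Sigma$ is $1/\cos(\im w)$. So the hyperbolic length $\ell_U(I)$ of an arc $I\subset T$ is the Euclidean length of $\sigma_U(I)$. By the maximum principle,
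\begin{equation}\label{eqn:harmonic}
 1-\tfrac{2}{\pi}\,|\im\sigma_U(z)|\leq\omega(z,T)\qquad(z\in U\setminus T).
\end{equation}

Now assume that $|T|\leq2/3$. Then $U$ lies in a rotated copy of one fixed slit sphere, whose hyperbolic density is bounded from below on $D(0,2)$. Hence there is a universal constant $c_0\in(0,1)$ such that
\begin{equation}\label{eqn:comparison}
 \dist_U(z,w)<c_0\rho\quad\Longrightarrow\quad|z-w|<\rho\qquad(w\in T,\ 0<\rho\leq1).
\end{equation}
Let $I\subset T$ be a closed arc of length $b$, and let $a$ and $c$ be the lengths of the components of $T\setminus I$. Mapping $T$ to $(0,\infty)$ by a M\"obius transformation, we see that
\[ \ell_{D_T}(I)=2\,\ell_{\Ch_T}(I)=\log\frac{\sin\pi(a+b)\,\sin\pi(b+c)}{\sin\pi a\,\sin\pi c}. \]
Since $s\leq\sin\pi s\leq\pi s$ on $[0,2/3]$, this gives
\begin{equation}\label{eqn:crossratio}
 \left|\ell_{D_T}(I)-\log\frac{(a+b)(b+c)}{ac}\right|\leq2\log\pi .
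\end{equation}

\subsection*{Rotations and quasisymmetric maps}
The arithmetic of $\theta$ enters only through the following standard fact.

\begin{lem}[Orbits of intervals]\label{lem:rotation}
Suppose that $\theta$ satisfies~\eqref{eqn:boundedtype}. For $0<t\leq1/15$, set $n(t):=\lceil3/(\kappa t)\rceil$ and $L:=40/\kappa^2+1$.
\begin{enumerate}[{\normalfont(a)}]
\item The translates by $j\theta$, $0\leq j<n(t)$, of a closed interval of length $t$ cover $\R/\Z$.
\item The translates by $j\theta$, $0\leq j\leq2n(t)$, of an interval of length $5t$ cover no point of $\R/\Z$ more than $L$ times.
\end{enumerate}
\end{lem}

\begin{proof}
Write $n=n(t)$. By Dirichlet's theorem, there is a reduced fraction $k/q$ with $q\leq n$ and $|q\theta-k|\leq1/n$. Then $q\geq\kappa n$. For $0\leq j<q$, the point $j\theta$ is within $1/n$ of $jk/q$. So the gaps between these points have length at most $1/q+2/n\leq t$, which proves~(a). The points $j\theta$, $0\leq j\leq 2n$, have mutual distances at least $\kappa/(2n)\geq\kappa^2t/8$, which proves~(b).
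\end{proof}

A \emph{normalised lift} is an increasing homeomorphism $H$ of $\R$ that commutes with $x\mapsto x+1$ and fixes each point of $\frac13\Z$. For an interval $J\subset\R$, let $\mu(J)$ be the length of $H(J)$. We say that $H$ is \emph{$M$-quasisymmetric} if $\mu(J)\leq M\mu(J')$ for all adjacent intervals $J,J'$ of equal length. An interval $J$ of length $y\leq1$ contains a dyadic interval of length at least $y/4$, so in this case
\begin{equation}\label{eqn:lowermass}
 \mu(J)\geq(M+1)^{-\log_2(4/y)}.
\end{equation}

If $H$ is $M$-quasisymmetric, then its Beurling--Ahlfors extension
\[ x+iy\mapsto\frac12\int_0^1\bigl(H(x+sy)+H(x-sy)\bigr)\,ds+\frac i2\int_0^1\bigl(H(x+sy)-H(x-sy)\bigr)\,ds \]
is a $4M^2$-quasiconformal diffeomorphism of the upper half-plane \cite[Chapter~IV]{Ahl66}. It commutes with translation by $1$. So it descends under $\ee$ to a $4M^2$-quasiconformal homeomorphism $E_H$ of $\overline\D$, with $E_H(0)=0$ and $E_H(\ee(x))=\ee(H(x))$. The formula shows that the Beltrami coefficient of $E_H$ at any given point of $\D\setminus\{0\}$ depends continuously on $H$, in the uniform topology. It also shows that
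\begin{equation}\label{eqn:height}
 -\log|E_H(\ee(x+iy))|\geq\tfrac{\pi}{2}\,\mu\bigl([x-y/2,x+y/2]\bigr).
\end{equation}

\section{Circle maps associated with invariant curves}\label{sec:circle}

Throughout this section, $f\in\Sp$ has an invariant Siegel disc $\Delta$ whose rotation number satisfies~\eqref{eqn:boundedtype}. Let $\phi\colon\D\to\Delta$ be a conformal map with $f(\phi(z))=\phi(\ee(\theta)z)$. Fix a number $N$ as in Definition~\ref{defn:tame} that works for all tame subsets of $S(f)$. Since $S(f)$ is finite, there is $r_0<1$ such that $\phi(D(0,r_0))$ contains all points of $\Delta$ that lie on the orbit of a singular value.

Let $r\in(\sqrt{r_0},1)$, and set $\phi_r(z):=\phi(rz)$ and $Z:=\phi_r(\overline\D)$. The objects constructed below depend on $r$. The letter $C$ denotes positive constants that depend only on $\theta$, $\#S(f)$ and $N$, and may change from one occurrence to the next.

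\subsection*{Reflection in an invariant curve}
We first make $Z$ round, while keeping the dynamics holomorphic outside $Z$. We use a fixed point argument in place of Shishikura's surgery.

\begin{prop}[Round models]\label{prop:model}
There are a normalised lift $H$, which is a real-analytic diffeomorphism, and a quasiconformal map $\Phi\colon\Ch\to\Ch$, such that
\begin{enumerate}[{\normalfont(a)}]
\item $\Phi\circ\phi_r=E_H$ on $\overline\D$;
\item $\Phi$ has the same maximal dilatation as $E_H$;
\item $G:=\Phi\circ f\circ\Phi^{-1}$ is meromorphic on $\E\setminus\{\xi\}$, where $\xi:=\Phi(\infty)$.
\end{enumerate}
\end{prop}

\begin{proof}
Given a quasisymmetric normalised lift $H$, we define a Beltrami coefficient $\nu_H$. On $Z$, it is the coefficient of $E_H\circ\phi_r^{-1}$. At other points whose orbit meets $Z$, it is obtained by pulling back under the iterate of first entry. Elsewhere it is zero. Then $\nu_H$ has the same norm as the coefficient of $E_H$, vanishes on $\Delta\setminus Z$, and satisfies $f^*\nu_H=\nu_H$ almost everywhere outside $Z$.

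Let $\Psi_H\colon\Ch\setminus Z\to\E$ be the quasiconformal homeomorphism with coefficient $\nu_H$ whose extension to the boundary sends $\phi_r(\ee(k/3))$ to $\ee(k/3)$, for $k=0,1,2$. Let $\widetilde H$ be the normalised lift of $\Psi_H\circ\phi_r|_{\T}$.

The map $\Psi_H\circ\phi_r$ is conformal for $1<|z|<1/r$. By reflection, it extends to a univalent meromorphic function on $\{r<|z|<1/r\}$ that fixes the cube roots of unity. Such functions form a compact family. Hence $\widetilde H$ is real-analytic, and $1/\Lambda\leq\widetilde H'\leq\Lambda$ for a number $\Lambda$ that depends only on $r$.

The set $\mathcal H$ of $\Lambda$-bi-Lipschitz normalised lifts is convex, and compact in the uniform topology. We have just seen that $H\mapsto\widetilde H$ maps it into itself. If $H_n\to H$ in $\mathcal H$, then $\nu_{H_n}\to\nu_H$ almost everywhere, with norms bounded away from $1$. Therefore $\Psi_{H_n}\to\Psi_H$ uniformly, and $H\mapsto\widetilde H$ is continuous. By Schauder's theorem, it has a fixed point $H$. For this choice, $\Psi_H$ and $E_H\circ\phi_r^{-1}$ agree on the analytic curve $\partial Z$. Together they form a quasiconformal map $\Phi$ with coefficient $\nu_H$, and this map has the stated properties.
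\end{proof}

By the reflection principle,
\[ g(z):=\begin{cases}G(z)&\text{if }z\notin\D,\\ G(z^*)^*&\text{if }z\in\D\end{cases} \]
defines a meromorphic function on $\Ch\setminus\{\xi,\xi^*\}$. It restricts to a diffeomorphism of $\T$, and with $h:=\ee\circ H$ we have
\[ g(h(x))=h(x+\theta). \]
All critical and asymptotic values of $g$ belong to the set $V$ that consists of $\Phi(S(f))\cup\{\xi\}$ and its reflection. So $g$ is a covering over $\Ch\setminus V$. We have $\#V\leq2\,\#S(f)+2$, and $V\cap\T=\emptyset$ by our choice of $r$.

Let us call a set $X\subset\Ch$ \emph{tame for $g$} if $\xi\notin X$ and $\Phi^{-1}(X)\cap S(f)$ is tame. Let $\delta$ be the largest number in $(0,1/10]$ such that $D(w,\delta)$ is tame for $g$ for every $w\in\T$. We call
\[ m=m(r):=\log(1/\delta)>2 \]
the \emph{depth} of the model.

\begin{lem}[Preimages of domains over an arc]\label{lem:pullback}
Let $U'$ be a domain over $g(T)$ with $\xi\notin U'$, and let $U$ be the component of $g^{-1}(U')$ containing $T$. Then $U$ is a domain over $T$, and $\xi\notin U$. If $U'$ is tame for $g$, then $g\colon U\to U'$ is proper, of degree at most $2N$.
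\end{lem}

\begin{proof}
The domain $\Phi^{-1}(U')\subset\C$ is simply-connected and $f$ is entire. So the component $W$ of $G^{-1}(U')$ containing $T$ is simply-connected. As $G$ is a homeomorphism on $\T$, we have $W\cap\T=T$. Thus $T$ is a crosscut of $W$, which divides it into the simply-connected domains $W\cap\D$ and $W\cap\E$. It follows that $(W\cap\E)\cup T\cup(W\cap\E)^*$ is a domain over $T$. It is mapped into $U'$ by $g$, while none of its boundary points is, and hence it equals $U$. If $U'$ is tame for $g$, then $G\colon W\to U'$ is proper of degree at most $N$, and the last claim follows by symmetry.
\end{proof}

\subsection*{The expansion estimate}
If there were no singular values, then $g$ would increase hyperbolic lengths along $\T$. The next result bounds the defect. It is essential that the depth enters only through its logarithm.

\begin{prop}[Expansion up to a logarithmic error]\label{prop:expansion}
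Let $T$ be an open arc such that $T':=g(T)$ has length at most $2/3$. Let $U'$ be a domain over $T'$. Let $U$ be a domain over $T$ that contains the component of $g^{-1}(U')$ containing $T$. Then, for every closed arc $I\subset T$,
\[ \ell_U(I)\leq\ell_{U'}(g(I))+C\log m\cdot\sum_{v\in V}\omega(v,T'). \]
\end{prop}

\begin{proof}
Set $\psi:=\sigma_U\circ(g|_T)^{-1}\circ\sigma_{U'}^{-1}$, an increasing diffeomorphism of $\R$. It is enough to show that
\begin{equation}\label{eqn:goal}
 \int_\R\max(\psi'(s)-1,0)\,ds\leq C\log m\cdot\sum_{v\in V}\omega(v,T').
\end{equation}
Let $Y:=\sigma_{U'}(V\cap U')$, and let $\rho$ be the hyperbolic density of $\Sigma\setminus Y$. The component of $g^{-1}(U'\setminus V)$ containing $T$ is a subdomain of $U$, and $g$ maps it as a covering onto $U'\setminus V$. Coverings are local isometries and inclusions do not expand, so
\begin{equation}\label{eqn:pick}
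 \psi'(s)\leq\rho(s)\qquad(s\in\R).
\end{equation}
If $Y=\emptyset$, we are done. Otherwise, set $d(s):=\dist(s,Y)$ and $\eta:=c_0\delta/4$. We divide $\R$ into three parts, according to the size of $d(s)$.

\smallskip
\emph{Points with $d(s)\geq1/2$.}
The map $w\mapsto\tanh((w-s)/2)$ takes $\Sigma$ conformally onto $\D$. For $y\in Y$, put $\tau_y(s):=|\tanh((y-s)/2)|$, and let $\tau(s)$ be the least of these numbers. Comparing $\Sigma\setminus Y$ with the preimage of $D(0,\tau(s))$, we get $\rho(s)\leq1/\tau(s)$. Since $d(s)\geq1/2$, the number $\tau(s)$ has a universal positive lower bound. Hence
\[ \rho(s)-1\leq C\sum_{y\in Y}\bigl(1-\tau_y(s)^2\bigr)
 =C\sum_{y\in Y}\frac{2\cos(\im y)}{\cosh(s-\re y)+\cos(\im y)}. \]
The integral over $\R$ of the last fraction is at most
\[ 2\pi\cos(\im y)\leq\pi^2\bigl(1-\tfrac2\pi|\im y|\bigr). \]
By~\eqref{eqn:harmonic} and~\eqref{eqn:pick}, this part contributes at most $C\sum_{v\in V}\omega(v,T')$ to~\eqref{eqn:goal}.

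The two remaining parts are empty unless $|\im y|<1/2$ for some $y\in Y$. In that case $\sum_{v\in V}\omega(v,T')>1/2$ by~\eqref{eqn:harmonic}. So it suffices to bound the integral of $\psi'$ over each of them by $C\log m$.

\smallskip
\emph{Points with $\eta\leq d(s)<1/2$.}
We estimate $\rho$ by means of round annuli, as in \cite{BP78}. Let $y$ be a point of $Y$ nearest to $s$, and put
\[ R_y:=\{0\}\cup\{\log|y'-y|\colon y'\in Y\setminus\{y\}\},\qquad\beta:=\dist(\log d(s),R_y). \]
If $\beta>0$, then the annulus $\{w\colon d(s)e^{-\beta}<|w-y|<d(s)e^{\beta}\}$ avoids $Y$ and lies in $D(y,1)\subset\Sigma$. Its hyperbolic density at $s$ is $\pi/(2\beta d(s))$. Also $\rho(s)\leq2/d(s)$, since $D(s,d(s))\subset\Sigma\setminus Y$. Together, these bounds give
\[ \rho(s)\leq\frac{4}{(1+\beta)\,d(s)}. \]
Fix $y\in Y$ and $k\in\Z$. The points $s$ with nearest point $y$ and $k\leq\log d(s)<k+1$ form a set of measure at most $2e^{k+1}$. So their contribution to the integral of $\rho$ is at most
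\[ \frac{8e}{1+\dist([k,k+1],R_y)}. \]
At most $Cm$ values of $k$ occur, because $\eta=c_0e^{-m}/4$. Moreover, $R_y$ has at most $\#V$ elements. Summing over $k$ and $y$, and comparing with the harmonic series, we obtain the bound $C\log m$.

\smallskip
\emph{Points with $d(s)<\eta$.}
These are covered by at most $\#V$ intervals of the form $J=[s_0-\eta,s_0+\eta]$. We claim that the length of $\psi(J)$ is at most $C$.

Every point of $D(s_0,3\eta)$ has hyperbolic distance less than $4\eta=c_0\delta$ from $s_0$. By~\eqref{eqn:comparison} and the definition of $\delta$, the domain $B':=\sigma_{U'}^{-1}(D(s_0,3\eta))$ is therefore tame for $g$. Let $B\subset U$ be the component of $g^{-1}(B')$ that meets $T$. By Lemma~\ref{lem:pullback}, the map $g\colon B\to B'$ is proper, of degree at most $2N$.

Let $u$ be the function that equals $1$ on $\overline{D(s_0,\eta)}$, vanishes outside $D(s_0,2\eta)$, and is affine in $|w-s_0|$ in between. Its Dirichlet integral is $3\pi$. Define $\widetilde u:=u\circ\sigma_{U'}\circ g\circ\sigma_U^{-1}$ on $\sigma_U(B)$, and $\widetilde u:=0$ elsewhere. Then $\widetilde u$ is a Lipschitz function with compact support in $\Sigma$, its Dirichlet integral is at most $6\pi N$, and $\widetilde u=1$ on $\psi(J)$. On each vertical segment of $\Sigma$ through a point of $\psi(J)$, the integral of $|\nabla\widetilde u|^2$ is at least $4/\pi$, by the Cauchy--Schwarz inequality. So $\psi(J)$ has length at most $3\pi^2N/2$. This proves the claim, and with it~\eqref{eqn:goal}.
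\end{proof}

\subsection*{Real bounds}
For $x\in\R$ and $0<t\leq1/15$, consider the arcs
\[ I(x,t):=h\bigl([x-t/2,x+t/2]\bigr),\qquad T(x,t):=h\bigl((x-5t/2,x+5t/2)\bigr). \]
Since $5t\leq1/3$ and $H$ fixes $\frac13\Z$, we always have $|T(x,t)|\leq2/3$. When $x$ and $t$ are understood, we write $I_j:=I(x+j\theta,t)$ and $T_j:=T(x+j\theta,t)$. Thus $g(I_j)=I_{j+1}$ and $g(T_j)=T_{j+1}$. Lemma~\ref{lem:rotation} shows that
\begin{equation}\label{eqn:sum}
 \sum_{j=0}^{2n(t)}\omega(z,T_j)\leq L\qquad(z\notin\T).
\end{equation}
Consequently, the errors in Proposition~\ref{prop:expansion} add up to at most $C\log m$ along the arcs $T_0,\dots,T_{2n(t)}$.

\begin{prop}[Polynomial bounds]\label{prop:realbounds}
For all $x\in\R$ and $0<t\leq1/15$,
\begin{equation}\label{eqn:realbound}
 \ell_{D_{T(x,t)}}(I(x,t))\leq C\log m.
\end{equation}
Furthermore, $H$ is $m^C$-quasisymmetric, and $E_H$ and $\Phi$ are $m^C$-quasiconformal.
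\end{prop}

\begin{proof}
Choose $x'$ so as to minimise $\mu([x'-t,x'+t])$. By Lemma~\ref{lem:rotation}, there is $j<n(t)$ such that $x+j\theta$ is within $t/2$ of $x'$, modulo $1$. Then $I_j\subset h([x'-t,x'+t])$. By the choice of $x'$, the arc $I_j$ is no longer than either component of $T_j\setminus I_j$. So $2\,\ell_{\Ch_{T_j}}(I_j)\leq\log(4\pi^2)$, by~\eqref{eqn:crossratio}. Since $g^{-1}(\Ch_{T_{i+1}})\subset\Ch_{T_i}$, we may apply Proposition~\ref{prop:expansion} to these slit spheres, for $i=0,\dots,j-1$. Summing, and using~\eqref{eqn:sum}, we obtain~\eqref{eqn:realbound}.

By~\eqref{eqn:crossratio} and~\eqref{eqn:realbound}, there is $\Gamma=m^C$ such that $I(x,t)$ is at most $\Gamma$ times as long as either component of $T(x,t)\setminus I(x,t)$. This holds for all $x$ and $t$. Hence, if $J$ is an interval of length at most $2/15$, then the concentric interval of twice the length has $\mu$-measure at most $3\Gamma\mu(J)$. Applying this twice, we see that $\mu(J')\leq9\Gamma^2\mu(J)$ for adjacent intervals of equal length $y\leq1/15$.

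Fifteen consecutive intervals of length $1/15$ have total measure $1$, so each of them has measure at least $(9\Gamma^2)^{-14}/15$. An interval of length $y\geq1/15$ therefore has measure between $(9\Gamma^2)^{-14}y/2$ and $16y$. This proves that $H$ is $m^C$-quasisymmetric. The last claim follows from Proposition~\ref{prop:model}.
\end{proof}

\section{Orbits of wild sets}\label{sec:orbits}

We keep the setting of Section~\ref{sec:circle}, and show that a large depth forces a wild set to follow the rotation. For a closed arc $I$, we write $D_I$ for the round disc over its interior.

\begin{prop}[Wild sets follow the rotation]\label{prop:shadow}
Suppose that $m$ is sufficiently large, depending only on $\theta$, $\#S(f)$ and $N$. Set $t:=e^{-\sqrt m}$. Then there are $x\in\R$ and a wild set $A\subset S(f)$ such that, for $v\in A$ and $0\leq j\leq n(t)$, the point $g^j(\Phi(v))$ is defined, belongs to $D_{I_j}$, and satisfies
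\begin{equation}\label{eqn:shadow}
 |g^j(\Phi(v))-h(x+j\theta)|\leq e^{-m/2}.
\end{equation}
\end{prop}

\begin{proof}
Since $\delta<1/10$, there is $w=h(x)$ such that $D(w,2\delta)$ is not tame for $g$. By~\eqref{eqn:lowermass} and Proposition~\ref{prop:realbounds}, the point $h(x+j\theta)$ divides $I_j$ into two arcs, each of Euclidean length at least
\[ \gamma:=\exp(-C\sqrt m\log m). \]

By~\eqref{eqn:sum}, and since $n(t)$ is large, there is $k$ with $n(t)\leq k\leq2n(t)$ and $\xi\notin D_{T_k}$. Put $U_k:=D_{T_k}$. For $j=k-1,\dots,0$, let $U_j$ be the component of $g^{-1}(U_{j+1})$ containing $T_j$. By Lemma~\ref{lem:pullback}, each $U_j$ is a domain over $T_j$ that omits $\xi$. Proposition~\ref{prop:expansion}, together with~\eqref{eqn:sum} and~\eqref{eqn:realbound}, gives
\begin{equation}\label{eqn:U0}
 \ell_{U_0}(I_0)\leq\ell_{U_k}(I_k)+C\log m\leq C\log m.
\end{equation}

We claim that $D(w,e^{-m/4})\subset U_0$. Indeed, let $z\notin U_0$ with $|z-w|\leq1/2$. Let $w'$ be the midpoint of $\T\setminus T_0$, so that $|w'-w|\geq1$. The map $y\mapsto1/(y-w')$ takes $U_0$ to a simply-connected plane domain. By Koebe's one-quarter theorem, the hyperbolic density of $U_0$ at a point $y\in T_0$ is thus at least
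\[ \frac{|z-w'|}{2\,|y-w'|\,|y-z|}\geq\frac{1}{8|y-z|}. \]
Integrating along $I_0$, starting at $w$, we obtain
\[ \ell_{U_0}(I_0)\geq\frac18\log\left(1+\frac{\gamma}{|z-w|}\right). \]
By~\eqref{eqn:U0}, it follows that $|z-w|\geq\gamma m^{-C}$. This exceeds $e^{-m/4}$ for large $m$, as claimed.

In particular, $\xi\notin D(w,2\delta)$. As this disc is not tame for $g$, the set
\[ A:=S(f)\cap\Phi^{-1}(D(w,2\delta)) \]
is wild. For $v\in A$, the claim shows that $\dist_{U_0}(\Phi(v),w)\leq Ce^{-3m/4}$. For $j\leq k$, the holomorphic map $g^j\colon U_0\to U_j$ does not increase hyperbolic distances. So~\eqref{eqn:shadow} follows from~\eqref{eqn:comparison}. Finally, $D_{I_j}$ contains $D(h(x+j\theta),\gamma/2)$, and $e^{-m/2}<\gamma/2$ for large $m$.
\end{proof}

It remains to transfer this information to the dynamical plane of $f$. The dilatation of $\Phi$ is too large for us to do so at any prescribed time $j$. However, it is tiny compared with $n(t)$, and so an area argument succeeds for most $j$.

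\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p$ be the period of $\Delta$. If~\ref{item:good} holds for $f^p$, then it holds for $f$. By Lemma~\ref{lem:tame}~\ref{item:tameiterate}, the same is true of~\ref{item:wild}. So we may assume that $p=1$, and use the models of Section~\ref{sec:circle}.

Suppose first that $m(r)$ stays bounded along some sequence $r\to1$. Extend $E_H$ to the sphere by reflection. By Proposition~\ref{prop:realbounds}, the maps $\Phi^{-1}\circ E_H$ are then uniformly quasiconformal. They agree with $\phi_r$ on $\D$, and hence converge there to the non-constant function $\phi$. So a subsequence converges to a quasiconformal map of the sphere that extends $\phi$, and $\Delta$ is a quasidisc. Theorem~\ref{thm:quoted} now yields~\ref{item:good}.

Otherwise, $m(r)\to\infty$ as $r\to1$. We restrict to a sequence $r\to1$ along which Proposition~\ref{prop:shadow} provides the same wild set $A$, and show that $A$ satisfies~\ref{item:wild}. As before, $t=e^{-\sqrt m}$.

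We first note that no point $v\in A$ is ever mapped into $\Delta$. Otherwise, let $k\geq0$ be minimal with $f^k(v)\in\Delta$. Since $g=G$ on $\E\setminus\{\xi\}$, we have $g^k(\Phi(v))=\Phi(f^k(v))$. By the choice of $r_0$, this point is of the form $E_H(z)$ with $|z|\leq r_0/r\leq\sqrt{r_0}$. By~\eqref{eqn:lowermass} and~\eqref{eqn:height}, its distance from $\T$ is at least $m^{-C'}$, where $C'$ is independent of $r$. This contradicts~\eqref{eqn:shadow} when $m$ is large. It follows that $g^j(\Phi(v))=\Phi(f^j(v))$ for all $j$, and so
\begin{equation}\label{eqn:inX}
 f^j(A)\subset X_j:=\Phi^{-1}(\overline{D_{I_j}})\qquad(0\leq j\leq n(t)).
\end{equation}

Next, we show that most of the sets $X_j$ are small. Lengths and areas are now spherical. By~\eqref{eqn:sum}, no point lies in more than $2L$ of the Jordan domains $W_j:=\Phi^{-1}(D_{T_j})$, $0\leq j\leq n(t)$. So their areas add up to at most $8\pi L$. Call $j$ \emph{good} if $t^{-1/2}\leq j\leq n(t)$ and the area of $W_j$ is at most $t^{1/2}$. All but $Ct^{-1/2}$ of the indices $j\leq n(t)$ are good.

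The set $D_{I_j}$ is a hyperbolic disc in $D_{T_j}$, with diameter $I_j$. By~\eqref{eqn:realbound}, the annulus between these two discs has modulus at least $m^{-C}$. Since $\Phi$ is $m^C$-quasiconformal, a bound of the same form holds for $W_j\setminus X_j$. If $j$ is good, then the length-area principle gives a Jordan curve in this annulus that separates its boundary components and has length at most
\[ \eps_r:=m^Ct^{1/4}. \]
Observe that $\eps_r\to0$ as $r\to1$. One side of the curve has diameter at most $\eps_r$, and the other contains a hemisphere. The side containing $X_j$ lies in $W_j$, and hence has small area. We conclude that $X_j$ has diameter at most $\eps_r$ for every good $j$.

Now let $\zeta\in\partial\Delta$ and $\eps>0$. The map $\phi$ has radial limits almost everywhere. As $\Delta$ is simply-connected, each neighbourhood of $\zeta$ meets $\partial\Delta$ in a set of positive harmonic measure. So there are $r_1<1$ and a set $B\subset\R/\Z$ of positive measure such that $\phi(r\ee(y))$ is within distance $\eps$ of $\zeta$ whenever $y\in B$ and $r_1<r<1$.

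By Lemma~\ref{lem:rotation}, the intervals of length $t$ centred at $x+j\theta$, with $j$ good, cover $\R/\Z$ up to a set of measure at most $Ct^{1/2}$. For $r$ close to $1$, one of them therefore contains a point $y\in B$. For the corresponding index $j$, we have $\phi(r\ee(y))=\Phi^{-1}(h(y))\in X_j$. By~\eqref{eqn:inX}, every point of $f^j(A)$ is then within distance $\eps+\eps_r$ of $\zeta$. Since $\eps$ was arbitrary and $j\geq t^{-1/2}\to\infty$, we have established~\ref{item:wild}.
\end{proof}

\section{Families with bounded Siegel discs}\label{sec:corollaries}

The orbit of an inactive singular value has only finitely many accumulation points in the Julia set. This is clear for pre-periodic and escaping points. For points of the Fatou set, it holds because functions in $\Sp$ have neither wandering domains nor Baker domains \cite{EL92}. Hence such an orbit tends to an attracting or parabolic cycle, or eventually stays in a compact subset of a cycle of Siegel discs. Since $\partial\Delta$ is an infinite subset of the Julia set, the set $A$ in Theorem~\ref{thm:main}~\ref{item:wild} contains no inactive singular value.

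\begin{proof}[Proof of Corollary~\ref{cor:finite}]
By Lemma~\ref{lem:tame}~\ref{item:tamefinite}, every wild set contains an asymptotic value. Both claims now follow from Theorem~\ref{thm:main} and the observation above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zakeri}]
The critical points of $f$ are the zeros of the polynomial $P'+PQ'$, and the only finite asymptotic value is $0$; see \cite[\S3]{Zak10}. As $f(0)=0$, Corollary~\ref{cor:finite} applies.
\end{proof}

\begin{remark}
In Corollary~\ref{cor:zakeri}, the dilatation of the quasidisc is bounded in terms of $\theta$, the period $p$ and the degrees of $P$ and $Q$. Indeed, these data bound $\#S(f^p)$ and $N$, and every wild set for $f^p$ contains $0$ by Lemma~\ref{lem:tame}. If $0\in\Delta$, then $0$ is the centre of $\Delta$ and $\Phi(0)=0$. Otherwise $\Phi(0)$ is a fixed point of $g$, while $|h(x+\theta)-h(x)|\geq m^{-C}$ by~\eqref{eqn:lowermass}. In both cases, \eqref{eqn:shadow} fails for $j=0$ or $j=1$ once $m$ is large. So the depth is uniformly bounded.
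\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:noasymptotic}]
By Lemma~\ref{lem:tame}~\ref{item:tamesingle}, every wild set has at least two elements. This proves the first claim. Under assumption~\ref{item:oneactive}, every wild set contains an inactive value, so~\ref{item:wild} is impossible. Under assumption~\ref{item:odd}, the only wild set is $S(f)=\{v,-v\}$, and $f^n(-v)=-f^n(v)$ for all $n$. So~\ref{item:wild} would imply that $\zeta=-\zeta$ for every $\zeta\in\partial\Delta$, which is absurd.
\end{proof}

\end{document}
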